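\documentclass[11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}

\title{Ancient K\"ahler--Ricci flows coming out of Tian--Yau metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct analogues of the King--Rosenau solution in every dimension. If a Fano manifold $X$ has a smooth anticanonical divisor $D$, then $X$ carries an ancient K\"ahler--Ricci flow which converges, as $t\to-\infty$, to the Tian--Yau metric of $X\setminus D$. This flow is of type II, and its scalar curvature is unbounded in the past. Conversely, an ancient flow which comes out of a current $\omega+dd^c\psi$ with $e^{-\psi}$ integrable is a shrinking K\"ahler--Einstein metric.
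\end{abstract}
\maketitle

\section*{Introduction}

Let $X$ be a Fano manifold of complex dimension $n$. In this note an \emph{ancient flow} on $X$ is a smooth family of K\"ahler metrics such that
\[
(KRF)\qquad \frac{\partial\omega_t}{\partial t}=-\Ric(\omega_t),\qquad \omega_t\in |t|\,c_1(X),\qquad -\infty<t<0 .
\]
It is of \emph{type I} if $|t|\sup_X|\mathrm{Rm}(\omega_t)|$ stays bounded as $t\to-\infty$, and of \emph{type II} otherwise. Shrinking solitons are of type I.

\medskip
On $\PP^1$, Daskalopoulos--Hamilton--\v{S}e\v{s}um \cite{DHS} proved that the only ancient flows are the round spheres and the solutions of King and Rosenau \cite{King,Ros}. The latter are of type II, and converge in the past to a flat cylinder on $\PP^1\setminus\{0,\infty\}$. We address the corresponding existence problem in higher dimension: \emph{does $\PP^n$, or a given Fano manifold of dimension $n\geq2$, carry an ancient flow of type II?}

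\medskip
Noncollapsed ancient K\"ahler--Ricci flows with nonnegative bisectional curvature were classified by Y.~Li \cite{Li}. Compact collapsed ancient Ricci flows have mostly been found through symmetry reductions, as in \cite{BKN}. Explicit torus-invariant local solutions of the K\"ahler--Ricci flow also occur in the study of deformed sigma models \cite{ByL}. We are not aware of an earlier construction of type II ancient flows on general Fano manifolds.

\medskip
Our tool is the regularizing property of complex Monge--Amp\`ere flows, in the form established by T\^o \cite{To} after Song--Tian \cite{ST}, Guedj--Zeriahi \cite{GZ} and Di Nezza--Lu \cite{DL}. In these works the flow starts from a rough potential. It is bounded from below by a convex combination of plurisubharmonic functions, and this bound controls all derivatives at later times. We apply this scheme with the initial time tending to $-\infty$. No approximate solution and no linear theory are needed.

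\medskip
Recall that if $D\in|-K_X|$ is smooth and $n\geq2$, then $X\setminus D$ carries the complete Ricci-flat K\"ahler metric $\omega_{TY}$ of Tian and Yau \cite{TY}. We write $R$ for the scalar curvature. The main result is the following.

\medskip
\textbf{Theorem A.} \textit{Let $X$ be a Fano manifold of dimension $n\geq2$ and let $D$ be a smooth anticanonical divisor. There is an ancient flow $(\omega_t)$ on $X$ such that, as $t\to-\infty$,}
\begin{enumerate}
\item \textit{$\omega_t\to\omega_{TY}$ in $C^\infty_{loc}(X\setminus D)$;}
\item \textit{$\omega_t/|t|$ converges weakly to the current of integration $[D]$;}
\item \textit{for each $x\in D$, the integral $\int_t^{-1}R(x,\tau)\,d\tau$ lies between two positive multiples of $|t|^n$.}
\end{enumerate}
\textit{In particular the flow is of type II and $\limsup_{t\to-\infty}|t|^{1-n}R(x,t)>0$ on $D$.}

\medskip
The theorem applies whenever $-K_X$ is globally generated, hence to $\PP^n$. It also applies to all del Pezzo surfaces and, by \cite{Sho}, to all Fano threefolds. We add a few comments.
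\begin{itemize}
\item By (2) the flow determines $D$. Smooth cubics thus give a continuous family of inequivalent ancient flows on $\PP^2$, in contrast with the situation on $\PP^1$.
\item If $X$ is K\"ahler--Einstein, then $\omega_t/|t|$ converges as $t\to0$, up to automorphisms, to the K\"ahler--Einstein metric \cite{TZ}. On $\PP^n$ the flow joins a Tian--Yau metric to the Fubini--Study metric. An elliptic counterpart is the degeneration of conical K\"ahler--Einstein metrics studied by Biquard--Guenancia \cite{BG}.
\item Brendle--Kapouleas \cite{BrK} found a compact ancient Ricci flow whose curvature tensor is unbounded in the past, while its Ricci curvature tends to zero. In Theorem A the scalar curvature itself is unbounded.
\end{itemize}

We also prove that a non-integrable singularity in the past, such as $[D]$, is necessary. Fix a K\"ahler form $\omega\in c_1(X)$.

\medskip
\textbf{Theorem B.} \textit{Let $(\omega_t)$ be an ancient flow on a Fano manifold $X$. Assume that for some sequence $t_j\to-\infty$ the forms $\omega_{t_j}/|t_j|$ converge weakly to $\omega+dd^c\psi$, with $e^{-\psi}\in L^1(X)$. Then $\omega_t=|t|\,\omega_{KE}$ for a K\"ahler--Einstein metric $\omega_{KE}$.}

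\medskip
Theorem A shows that this is sharp: there $e^{-\lambda\psi}$ is integrable for every $\lambda<1$. In Section \ref{flat} we show moreover that on a toric Fano manifold every flat metric $dd^cQ(\log|z_1|^2,\dots,\log|z_n|^2)$, with $Q$ a positive definite quadratic form, is the backward limit of an ancient flow.

\medskip
Our flows are canonical, since they are the largest ones lying below the Ricci-flat potential. We do not prove that they are the only ancient flows with the given backward limit. Non-toric Fano manifolds without a smooth anticanonical divisor, which can only occur when $n\geq4$, are not covered by our existence results.

\medskip
Plurisubharmonic envelopes were used to describe a different asymptotic regime of the K\"ahler--Ricci flow by Berman--Lu \cite{BL}. The toric statement is reminiscent of the ancient mean curvature flows of \cite{BLT}. Flows which start from a divisor at a \emph{finite} time are studied in \cite{DL,DGL1,DGL2}. They remain singular for a while, whereas ours are smooth on $X$ at all times.

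\medskip
Section \ref{prelim} collects the tools and explains the strategy. The a priori estimates are established in Section \ref{estimates}. Theorem A is proved in Section \ref{proofA} and Theorem B in Section \ref{rigidity}. Section \ref{flat} deals with toric manifolds.

\section{Preliminaries and strategy}\label{prelim}

\subsection{The Monge--Amp\`ere flow}
We set $dd^c=\frac{i}{2\pi}\partial\bar\partial$, and $\Ric(\mu)=-dd^c\log\mu$ for a volume form $\mu$. Along a flow we write $\Delta_t=\tr_{\omega_t}dd^c$ and $R=\tr_{\omega_t}\Ric(\omega_t)$. A dot denotes $\partial/\partial t$, and throughout the paper
\[
s:=-t>0 .
\]
Let $\mu$ be a smooth volume form with $\Ric(\mu)=\omega$. Solutions of $(KRF)$ are exactly the families $\omega_t=s\omega+dd^c\f_t>0$ such that
\[
(MAF)\qquad \dot\f_t=\log\frac{(s\omega+dd^c\f_t)^n}{\mu}.
\]
Smooth strictly $s_1\omega$-psh data at time $-s_1$ give a smooth solution on $X\times[-s_1,0)$, by \cite{Cao}. By the maximum principle, two solutions which are ordered at some time remain so afterwards.

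\begin{lem}\label{concave}
Along an ancient flow one has $\ddot\f_t=-R\leq0$.
\end{lem}

\begin{proof}
Differentiating $(MAF)$ gives $\ddot\f_t=-R$. Since $(\partial_t-\Delta_t)R=|\Ric|^2\geq R^2/n$, we have $R\geq-n/(t-t_0)$ for every $t_0<t$. Let $t_0\to-\infty$.
\end{proof}

\subsection{Regularizing estimates}
We use the following case of the estimates in \cite[Section 2]{To}; see also \cite{ST,GZ}. The constant does not depend on any derivative of the initial data.

\begin{thm}\label{smoothing}
Let $t_0<t_1<t_2<0$, $A>0$ and $k\in\mathbb N$. There is $C>0$ such that every smooth solution of $(MAF)$ on $X\times[t_0,t_2]$ with $|\f_{t_0}|\leq A$ satisfies $\|\f\|_{C^k(X\times[t_1,t_2])}\leq C$.
\end{thm}

We also need the parabolic Schwarz lemma \cite{SoW}: there is $B\geq0$, depending only on $\omega$, such that
\begin{equation}\label{schwarz}
(\partial_t-\Delta_t)\log\tr_{\omega_t}\omega\leq B\tr_{\omega_t}\omega .
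\end{equation}
Finally we recall the interior estimates of \cite{SW}. If a K\"ahler--Ricci flow satisfies $A^{-1}\omega\leq\omega_t\leq A\omega$ on a coordinate ball for $t\in[t_1-1,t_1]$, then on a smaller ball each derivative of $\omega_{t_1}$ is bounded by a constant depending only on $A$, $\omega$, the balls and the order of the derivative.

\subsection{Calabi--Yau potentials}
Let $\sigma$ be a nonzero section of $-K_X$, with divisor $D$, and let $M=X\setminus D$. Then $\Omega=\sigma^{-1}$ is a holomorphic volume form on $M$, and we set $\nu=i^{n^2}\Omega\wedge\bar\Omega$. Choose a metric $h$ on $-K_X$ with curvature $\omega$, scaled so that
\[
\ell:=-\log|\sigma|_h^2\geq1 .
\]
On $M$ we have $dd^c\ell=\omega$. We take $\mu=e^{-\ell}\nu$, which extends to a smooth volume form on $X$ with $\Ric(\mu)=\omega$. To a solution of $(MAF)$ we associate the function $\Phi_t:=\f_t+s\ell$ on $M$. It satisfies
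\begin{equation}\label{flowM}
\omega_t=dd^c\Phi_t,\qquad \dot\Phi_t=\log\frac{(dd^c\Phi_t)^n}{\nu}.
\end{equation}

\begin{defi}\label{CY}
A smooth strictly psh function $U$ on $M$ is a \emph{Calabi--Yau potential of exponent $p>1$} if $(dd^cU)^n=\nu$ and there are a continuous psh function $\rho$ on $M$ and a constant $C_0$ such that
\[
C_0^{-1}\ell\leq\rho\leq C_0\ell,\qquad |U-\rho^p|\leq C_0 .
\]
\end{defi}

Such a function is a stationary solution of \eqref{flowM}. Adding a constant, we always assume $U\geq1$. Then $U$, $\rho^p$ and $\ell^p$ are comparable on $M$. We set
\[
q:=\frac p{p-1},\qquad \kappa:=q-1=\frac1{p-1},\qquad\text{so that }\ \kappa p=q .
\]

\subsection{Strategy of the proof}
Theorem A is a special case of the next result.

\begin{thm}\label{main}
Let $U$ be a Calabi--Yau potential of exponent $p$. There is a solution $\f$ of $(MAF)$ on $X\times(-\infty,0)$ with the following properties.
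\begin{enumerate}
\item For large $s$ one has $0\leq U-\Phi_t\leq C(U^2s^{-q}+s^{-\kappa})$ on $M$.
\item Every solution $\f'$ on $X\times(-\infty,0)$ such that $\Phi'_t\leq U$ for all $t$ satisfies $\f'\leq\f$.
\item As $t\to-\infty$, $\omega_t\to dd^cU$ in $C^\infty_{loc}(M)$ and $\omega_t/s\to[D]$ weakly on $X$.
\item For each $x\in D$ and large $s$, the integral $\int_t^{-1}R(x,\tau)\,d\tau$ lies between two positive multiples of $s^\kappa$.
\end{enumerate}
\end{thm}

The proof has three steps.
\begin{itemize}
\item We truncate $U$ to psh functions $P_a$ which grow like $a\ell$, and we start the flow at time $-j$ from $P_j$, slightly regularized. The function $U$ is an upper barrier.
\item A single truncation cannot serve as a lower barrier, because its Monge--Amp\`ere measure vanishes near $D$. We average all the truncations against a weight with polynomial tails. The result is a subsolution up to an error $O(s^{-q})$, which is integrable in time.
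\item The bounds so obtained do not depend on $j$. Theorem \ref{smoothing} lets us pass to the limit.
\end{itemize}

\section{A priori estimates}\label{estimates}

We fix a Calabi--Yau potential $U$ of exponent $p$. The letters $c,C$ denote positive constants which depend only on $X,\omega,\sigma,h$ and $U$.

\subsection{Truncating the potential}
For $a\geq0$, let $\mathcal L_a$ be the set of psh functions $u$ on $M$ such that $u-a\ell$ is bounded above. Then $u-a\ell$ extends to an $a\omega$-psh function on $X$. Set
\[
P_a:=\sup\{u\in\mathcal L_a:\ u\leq U\}.
\]
This is nondecreasing in $a$, and $P_a\geq\min U\geq1$.

\begin{lem}\label{envelope}
The function $P_a$ belongs to $\mathcal L_a$, and there is $C_1$ such that
\begin{equation}\label{Pbounds}
a\ell-C_1a^q\leq P_a\leq a\ell+C_1(1+a).
\end{equation}
Moreover $P_a\geq U-2C_0$ on $\{\rho\leq r_a\}$, where $r_a=(a/(pC_0))^\kappa$.
\end{lem}

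\begin{proof}
Fix a ball $B_0\Subset M$. By compactness of normalized $\omega$-psh functions, every $a\omega$-psh function $v$ satisfies $\sup_Xv\leq\sup_{B_0}v+Ca$. Applied to $v=u-a\ell$, this gives the upper bound in \eqref{Pbounds}. The upper semicontinuous regularization of $P_a$ is therefore in $\mathcal L_a$. It is at most $U$, so it equals $P_a$.

Since $U\geq c\ell^p$, Young's inequality gives $a\ell-C_1a^q\leq U$ for $C_1$ large. This proves the lower bound.

Let $T(r)=r^p$ for $0\leq r\leq r_a$, extended by its tangent line for $r\geq r_a$. The function $T$ is convex and nondecreasing. We have $T(\rho)\leq\rho^p\leq U+C_0$ and $T(\rho)\leq pr_a^{p-1}\rho\leq a\ell$. Hence $P_a\geq T(\rho)-C_0$, which implies the last claim.
\end{proof}

We need truncations which are exactly proportional to $U$ on a large set.

\begin{lem}\label{psi}
There are $K\geq1$ and psh functions $\psi_a$ on $M$, nondecreasing in $a\geq0$, such that $P_a-1\leq\psi_a\leq P_a$ and, with $\e_a:=Ka^{-q}$,
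\[
\psi_a=(1-\e_a)U\quad\text{on }\{\e_aU<1\},\qquad\text{whenever }\e_a\leq\tfrac12 .
\]
\end{lem}

\begin{proof}
On $\{\rho\geq r_a/2\}$ we have $U\geq c\rho^p\geq c'a^q$. Choose $K$ so that
\begin{equation}\label{Kchoice}
\e_aU\geq2C_0+1\quad\text{on }\{\rho\geq r_a/2\}.
\end{equation}
If $a=0$ or $\e_a>1/2$, put $\psi_a=P_a-1$. Otherwise put
\[
\psi_a=\begin{cases}\max\{(1-\e_a)U,\ P_a-1\}&\text{on }\{\rho<r_a\},\\ P_a-1&\text{on }\{\rho\geq r_a\}.\end{cases}
\]
By \eqref{Kchoice} and Lemma \ref{envelope}, $(1-\e_a)U\leq P_a-1$ on $\{r_a/2\leq\rho\leq r_a\}$. Thus $\psi_a$ is psh. It lies in $\mathcal L_a$ and is at most $U$, so $\psi_a\leq P_a$. It is nondecreasing in $a$ because $r_a$, $1-\e_a$ and $P_a$ are. Finally, if $\e_aU<1$ at a point, then $\rho<r_a/2$ there by \eqref{Kchoice}, and $(1-\e_a)U>U-1\geq P_a-1$.
\end{proof}

\subsection{An ancient subsolution}
Fix an integer $N\geq pq$. Note that $N>q$ and $N\geq4$. Set
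\[
b=\int_0^\infty\frac{dy}{1+y^N}\in[1,2],\qquad w(\tau)=\frac1{1+(b\tau)^N},\qquad m=-w' .
\]
Then $m$ is a probability density on $(0,\infty)$ with mean $\int_0^\infty w=1$, and both $\int\tau^qm$ and $\int\tau^{-q}m$ are finite. For $s\geq1$ we define
\[
\Psi_s:=\int_0^\infty\psi_{s\tau}\,m(\tau)\,d\tau .
\]
The family $\psi_a$ is monotone and $0\leq\psi_a\leq U$. Hence $\Psi_s$ is the decreasing limit of upper Riemann sums, and is psh.

For fixed $x$, let $d\psi_a(x)$ be the Stieltjes measure of $a\mapsto\psi_a(x)$ on $[0,\infty)$. Integration by parts gives $\Psi_s(x)=\psi_0(x)+\int w(a/s)\,d\psi_a(x)$. Thus $\Psi_s(x)$ is $C^1$ in $s$, and
\begin{equation}\label{speed}
\partial_s\Psi_s(x)=\frac Ns\int\frac{(ba/s)^N}{\big(1+(ba/s)^N\big)^2}\,d\psi_a(x).
\end{equation}
In particular $0\leq\partial_s\Psi_s\leq NU/s$, so $\Psi$ is upper semicontinuous in $(x,s)$.

\begin{prop}\label{sub}
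For $s\geq1$ we have
\begin{equation}\label{Psibounds}
0\leq\Psi_s\leq P_s,\qquad \Psi_s\geq s\ell-Cs^q,\qquad U-\Psi_s\leq CU^2s^{-q}.
\end{equation}
Moreover, there are $s_0\geq1$ and $C_2$ with the following property. For each $s\geq s_0$ and $x\in M$ there is $\theta\in(0,1]$ such that $\Psi_s-\theta U$ is psh near $x$ and
\begin{equation}\label{key}
-2n\log\theta\leq\partial_s\Psi_s(x)+C_2s^{-q}.
\end{equation}
\end{prop}

\begin{proof}
Integrating \eqref{Pbounds} and using that $m$ has mean $1$, we get $s\ell-Cs^q\leq\Psi_s\leq s\ell+C_1(1+s)$. Since $\Psi_s\leq U$, it follows that $\Psi_s\leq P_s$.

Fix $x\in M$ and put $\beta=(2KU(x))^{1/q}$. As $U$ is comparable to $\ell^p$,
\begin{equation}\label{beta}
c\beta^\kappa\leq\ell(x)\leq C\beta^\kappa .
\end{equation}
For $a>\beta$ we have $\e_a<1/(2U(x))\leq1/2$. By Lemma \ref{psi},
\begin{equation}\label{core}
\psi_a=(1-\e_a)U\ \text{ on the neighbourhood }\{U<2U(x)\}\text{ of }x,\ \text{ for all }a>\beta .
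\end{equation}
Hence $U(x)-\psi_a(x)\leq(\beta/a)^qU(x)$ for $a>\beta$. The same inequality is trivial for $a\leq\beta$. Integrating it gives the last bound in \eqref{Psibounds}.

\smallskip
\textbf{Step 1: the density.} By \eqref{core}, $\Psi_s-\theta U$ is psh near $x$ for
\[
\theta=\int_{\beta/s}^\infty(1-\e_{s\tau})\,m(\tau)\,d\tau=w(\beta/s)\,(1-\bar\e).
\]
Here $\bar\e\leq1/2$ is the average of $\e_{s\tau}$ over $\{\tau>\beta/s\}$ with respect to $m$. As $\e_a$ is decreasing in $a$, $\bar\e$ is at most the average over $(0,\infty)$, which is $Cs^{-q}$. Therefore
\begin{equation}\label{theta}
-\log\theta\leq\log\big(1+(2\beta/s)^N\big)+Cs^{-q}.
\end{equation}

\smallskip
\textbf{Step 2: the speed.} Let $y=\min\{\beta,s\}$ and $a=\delta y$. By \eqref{beta} we can fix $\delta\in(0,1/2]$, independent of $x$ and $s$, so that $C_1a^\kappa\leq\ell(x)/4$. Then \eqref{Pbounds} gives, at $x$,
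\[
\psi_a-\psi_{a/2}\geq\tfrac12a\ell-C_1a^q-C(1+a)\geq\tfrac14a\ell-C(1+a).
\]
By \eqref{beta} again, there is a constant $y_0$ such that the right-hand side is at least $a\ell/8$ when $y\geq y_0$. On the interval $[a/2,a]$ the integrand in \eqref{speed} is at least $c(y/s)^N$. Consequently
\begin{equation}\label{speed2}
\partial_s\Psi_s(x)\geq c_1(y/s)^{N+1}\beta^\kappa\qquad\text{if }y\geq y_0,
\end{equation}
for a constant $c_1>0$.

\smallskip
\textbf{Step 3: conclusion.} Put $L=2^{N+1}n/c_1$. Choose $s_0\geq\max\{1,y_0\}$ so large that $(Ls_0)^{1/q}\geq y_0$ and $c_1r^\kappa\geq2n\log(1+(2r)^N)$ for all $r\geq s_0$. Let $s\geq s_0$. There are three cases.
\begin{itemize}
\item If $\beta\geq s$, then \eqref{speed2} gives $\partial_s\Psi_s(x)\geq c_1\beta^\kappa\geq2n\log(1+(2\beta/s)^N)$.
\item If $\beta<s$ and $\beta^q\geq Ls$, then $y=\beta\geq y_0$, and \eqref{speed2} gives
\[
\partial_s\Psi_s(x)\geq c_1(\beta/s)^N\,\beta^q/s\geq2n(2\beta/s)^N .
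\]
\item If $\beta^q<Ls$, then $(2\beta/s)^N\leq Cs^{-N/p}\leq Cs^{-q}$, while $\partial_s\Psi_s(x)\geq0$.
\end{itemize}
In each case \eqref{key} follows from \eqref{theta}.
\end{proof}

\subsection{Bounding $\f_t$}

\begin{prop}\label{C0}
Let $S>s_0$ and $\gamma\geq0$. Let $\f$ be a smooth solution of $(MAF)$ on $X\times[-S,-s_0]$ with $P_S\leq\Phi_{-S}\leq U+\gamma$. Then
\[
\Psi_s-\frac{C_2}\kappa s^{-\kappa}\leq\Phi_t\leq P_s+\gamma\qquad\text{for }s_0\leq s\leq S .
\]
\end{prop}

\begin{proof}
Fix $\eta\in(0,1/2)$ and use $s\in[s_0,S]$ as the time variable, so that $\partial_s\Phi=-\dot\Phi$.

The function $G=U-\Phi_t+\eta(S-s)$ tends to $+\infty$ along $D$, because $p>1$. It thus attains its minimum on $M\times[s_0,S]$. At a minimum point with $s<S$ we would have $\partial_sG\geq0$ and $dd^c\Phi_t\leq dd^cU$. The second inequality gives $\dot\Phi_t\leq0$ by \eqref{flowM}, so that $\partial_sG=\dot\Phi_t-\eta<0$, a contradiction. Hence $G\geq-\gamma$. Letting $\eta\to0$ we get $\Phi_t\leq U+\gamma$. Since $\Phi_t\in\mathcal L_s$, the upper bound follows.

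For the lower bound, consider
\[
H=\Phi_t-(1-\eta)\Psi_s+\int_s^S\big(C_2r^{-q}+(2n+1)\eta\big)\,dr .
\]
This function is lower semicontinuous, and $H-\eta s\ell$ is bounded below by \eqref{Psibounds} and \eqref{Pbounds}. So $H$ attains its minimum at some $(x,s)\in M\times[s_0,S]$. Suppose that $s<S$, so that $\partial_sH\geq0$ there. Let $\theta$ be given by Proposition \ref{sub}. Up to a constant, the smooth function $\Phi_t-(1-\eta)\theta U$ touches the psh function $(1-\eta)(\Psi_s-\theta U)$ from above at $x$. Hence $dd^c\Phi_t\geq(1-\eta)\theta\,dd^cU$ at $x$. By \eqref{flowM} and \eqref{key},
\[
\partial_s\Phi\leq-n\log(1-\eta)-n\log\theta\leq2n\eta+\tfrac12\partial_s\Psi_s+\tfrac12C_2s^{-q}.
\]
As $\partial_s\Psi_s\geq0$ and $1-\eta>1/2$, we obtain $\partial_sH\leq-\eta$, a contradiction.

The minimum is therefore attained at $s=S$, where $H\geq P_S-\Psi_S\geq0$. Letting $\eta\to0$ completes the proof.
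\end{proof}

\subsection{Bounding the metric away from $D$}

\begin{lem}\label{C2}
Let $\f$ be a solution of $(MAF)$ on $X\times(-\infty,0)$ with $\Phi_t\leq U$ and $\dot\Phi_t\leq0$. There is a constant $C'$ such that, for all large $s$,
\[
\tr_{\omega_t}\omega\leq C'e^U\qquad\text{and}\qquad\omega_t^n\leq\nu\qquad\text{on }M .
\]
\end{lem}

\begin{proof}
The second inequality is $\dot\Phi_t\leq0$. In this proof, constants may depend on $\f$ but not on time. Let $u=\tr_{\omega_t}\omega$ and $A=B+1$, with $B$ as in \eqref{schwarz}. For $t\leq-A-1$ we have $\Phi_t\geq\Phi_{-A-1}$, hence
\begin{equation}\label{proper}
\Phi_t-A\ell\geq\ell-C .
\end{equation}
Fix $t_1\leq-A-1$. On $M\times[t_1-1,t_1]$ set $\tau=t-t_1+1$ and
\[
H=\tau\log u-(\Phi_t-A\ell).
\]
By \eqref{proper}, $H$ attains its maximum, and $H\leq C$ when $\tau=0$. The arithmetic--geometric mean inequality gives $-\dot\Phi_t=\log(e^\ell\mu/\omega_t^n)\leq\ell+n\log u+C$. At a maximum point with $\tau>0$, \eqref{schwarz} therefore yields
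\[
0\leq(\partial_t-\Delta_t)H\leq\log u+Bu-\dot\Phi_t+n-Au\leq(n+1)\log u-u+\ell+C .
\]
Thus $u\leq C\ell$ at this point, and $H\leq\log(C\ell)-\ell+C$ there by \eqref{proper}. So $H\leq C$ everywhere. At $t=t_1$ this gives $\log u\leq C+\Phi_{t_1}\leq C+U$.
\end{proof}

\section{Proof of Theorem A}\label{proofA}

We first prove Theorem \ref{main}.

\subsection{Existence and maximality}
Let $j>s_0$ be an integer. By \eqref{Pbounds}, $P_j-j\ell$ extends to a bounded $j\omega$-psh function on $X$. It is the decreasing limit of smooth strictly $j\omega$-psh functions \cite{BK}. The function $U-j\ell$ is continuous from $X$ to $(-\infty,+\infty]$. By compactness, one of these approximants is therefore less than $U-j\ell+1/j$. Let $\f^j$ be the solution of $(MAF)$ on $X\times[-j,0)$ starting from it. Then
\[
P_j\leq\Phi^j_{-j}\leq U+1/j .
\]
Proposition \ref{C0}, together with \eqref{Pbounds} and \eqref{Psibounds}, gives
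\[
-Cs^q\leq\f^j_t\leq Cs\qquad\text{for }s_0\leq s\leq j ,
\]
with $C$ independent of $j$. By Theorem \ref{smoothing}, a subsequence converges smoothly on compact subsets of $X\times(-\infty,0)$ to a function $\f$. Since $\dot\f^j$ is locally bounded, the limiting forms $\omega_t$ are K\"ahler, and $\f$ solves $(MAF)$. For $s\geq s_0$ it satisfies
\begin{equation}\label{sandwich}
\Psi_s-Cs^{-\kappa}\leq\Phi_t\leq U,\qquad \f_t\geq-Cs^q .
\end{equation}
With \eqref{Psibounds}, this proves (1).

If $\f'$ is as in (2), then $\Phi'_{-j}\leq P_j\leq\Phi^j_{-j}$. Hence $\f'\leq\f^j$ for $t\geq-j$, and (2) follows in the limit.

\subsection{Convergence as $t\to-\infty$}
By (1), $\Phi_t\to U$ locally uniformly on $M$. By Lemma \ref{concave}, $\Phi_t$ is concave in $t$. A concave function with a finite limit at $-\infty$ is nonincreasing, so $\dot\Phi_t\leq0$ and $\Phi_t\leq U$ for all $t<0$.

Lemma \ref{C2} now shows that, on each compact subset of $M$, the metrics $\omega_t$ are uniformly equivalent to $\omega$ for large $s$. By the interior estimates of \cite{SW}, they are bounded in $C^\infty_{loc}(M)$. They converge weakly to $dd^cU$, hence they converge smoothly.

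The $\omega$-psh functions $\f_t/s=\Phi_t/s-\ell$ converge to $-\ell$ locally uniformly on $M$, hence in $L^1(X)$. By the Poincar\'e--Lelong formula, $\omega_t/s\to\omega-dd^c\ell=[D]$. This proves (3).

\subsection{The curvature along $D$}
Fix $x\in D$. Here constants may depend on $x$. Take a small holomorphic disc with coordinate $\zeta$, centred at $x$, whose closure meets $D$ only at $x$. On this disc $\ell=-k\log|\zeta|^2+O(1)$ for some $k\geq1$, and $\omega$ has a bounded potential.

Let $Z$ be large. On the circle $|\zeta|^2=e^{-Z}$ we have $\f_t\leq U-s\ell\leq CZ^p-sZ+Cs$. By the maximum principle for subharmonic functions, the same bound holds at $x$, with a larger $C$. Choosing $Z=\delta s^\kappa$ with $\delta$ small, we get $\f_t(x)\leq-cs^q$ for large $s$.

Set $F(s)=-\f_{-s}(x)$. By \eqref{sandwich} we have $cs^q\leq F(s)\leq Cs^q$ for large $s$. By Lemma \ref{concave}, $F''(s)=R(x,-s)\geq0$. Convexity gives
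\[
\frac{F(s)-F(1)}{s-1}\leq F'(s)\leq\frac{F(2s)-F(s)}s .
\]
So $\int_t^{-1}R(x,\tau)\,d\tau=F'(s)-F'(1)$ is comparable to $s^\kappa$. This proves (4) and completes the proof of Theorem \ref{main}. \qed

\medskip
A type I flow satisfies $\int_t^{-1}R\,d\tau=O(\log s)$. The flows of Theorem \ref{main} are therefore of type II.

\subsection{The Tian--Yau potential}
Let $n\geq2$ and let $D$ be smooth. We use the Tian--Yau theorem \cite[Section 4]{TY} in the following form; see also \cite{Hein} and \cite[Section 3]{HSVZ}. There are a positively curved metric $h'$ on $-K_X$, a constant $c_0>0$ and a smooth function $U$ on $M$ such that $\omega_{TY}=dd^cU$ is a complete K\"ahler metric, $(dd^cU)^n=\nu$, and
\[
U-c_0\big(-\log|\sigma|^2_{h'}\big)^{\frac{n+1}n}\quad\text{is bounded near }D .
\]
Put $p=(n+1)/n$ and $\rho=c_0^{1/p}\max\{-\log|\sigma|^2_{h'},1\}$. The function $\rho$ is continuous, psh and comparable to $\ell$. Thus $U$ is a Calabi--Yau potential of exponent $p$, and $\kappa=n$. Theorem A follows from Theorem \ref{main}. \qed

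\section{Rigidity of ancient flows}\label{rigidity}

We now prove Theorem B. The argument combines Theorem \ref{smoothing} with an integrability argument in the spirit of Tian's $\alpha$-invariant.

\begin{proof}[Proof of Theorem B]
\textbf{Step 1.} Set $s_j=|t_j|$ and consider the ancient flows $\omega^j_t=\omega_{s_jt}/s_j$. Let $\f^j$ be the corresponding solutions of $(MAF)$, normalized so that $\psi_j:=\f^j_{-1}$ has supremum $0$. We may assume $\sup_X\psi=0$, and then $\psi_j\to\psi$ in $L^1(X)$.

By the openness theorem \cite{Ber}, $e^{-\lambda'\psi}$ is integrable for some $\lambda'>1$. Fix $\lambda\in(1,\lambda')$. By the semicontinuity theorem of \cite{DK}, the integrals $\int_Xe^{-\lambda\psi_j}\mu$ are bounded.

\smallskip
\textbf{Step 2.} The maximum principle gives $\f^j_t\leq C$ for $-1\leq t<0$. Choose $t_*\in(-1,0)$ with $r:=\lambda(1+t_*)>1$. By Lemma \ref{concave},
\[
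\log\frac{(\omega^j_{t_*})^n}\mu=\dot\f^j_{t_*}\leq\frac{\f^j_{t_*}-\psi_j}{1+t_*}\leq\frac{C-\psi_j}{1+t_*}.
\]
The densities $(\omega^j_{t_*})^n/\mu$ are thus bounded in $L^r(\mu)$. By Ko\l odziej's estimate \cite{Kol}, the oscillation of $\f^j_{t_*}$ is bounded. Subtracting constants and applying Theorem \ref{smoothing}, we find that a subsequence of $\omega^j_t$ converges smoothly to a K\"ahler--Ricci flow $\omega^\infty_t$ on $X\times(t_*,0)$.

\smallskip
\textbf{Step 3.} Let $\mathcal M$ be the Mabuchi energy on K\"ahler metrics in $c_1(X)$. Along $(KRF)$, the function $t\mapsto\mathcal M(\omega_t/|t|)$ is nonincreasing, and its derivative vanishes only when $\omega_t/|t|$ is K\"ahler--Einstein. Let $\mathcal M_0\in\R\cup\{+\infty\}$ be its limit as $t\to-\infty$. For $t\in(t_*,0)$ we have
\[
\mathcal M(\omega^\infty_t/|t|)=\lim_j\mathcal M\big(\omega_{s_jt}/|s_jt|\big)=\mathcal M_0 .
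\]
So $\mathcal M_0$ is finite and $\omega^\infty_t/|t|$ is K\"ahler--Einstein. K\"ahler--Einstein metrics minimize $\mathcal M$ \cite{BM}, hence $\mathcal M_0=\min\mathcal M$.

It follows that $\mathcal M(\omega_t/|t|)$ is constant, so $\omega_t/|t|$ is K\"ahler--Einstein for every $t$. The equation then reads $\partial_t\omega_t=-\omega_t/|t|$, which says that $\omega_t/|t|$ does not depend on $t$.
\end{proof}

The forms $\omega_t/|t|$ always have weak cluster points as $t\to-\infty$. If the flow is invariant under a compact group $G\subset\mathrm{Aut}(X)$, so are these currents. We deduce the following.

\begin{cor}
If Tian's invariant satisfies $\alpha_G(X)>1$, then every $G$-invariant ancient flow on $X$ is a shrinking K\"ahler--Einstein metric.
\end{cor}

\section{Starting from a flat metric}\label{flat}

Let $X$ be a toric Fano manifold and $D$ its toric boundary, so that $M=(\C^*)^n$. We write $x_k=\log|z_k|^2$.

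\begin{thm}
For every positive definite quadratic form $Q$ on $\R^n$ there is an ancient flow of type II on $X$ such that, as $t\to-\infty$, $\omega_t\to dd^cQ(x)$ in $C^\infty_{loc}((\C^*)^n)$ and $\omega_t/|t|\to[D]$ weakly.
\end{thm}

\begin{proof}
Let $U=1+Q(x)$. The metric $dd^cU$ is flat, and $(dd^cU)^n=\nu$ if $\sigma$ is a suitable multiple of $z_1\partial_{z_1}\wedge\dots\wedge z_n\partial_{z_n}$. The function $\rho=U^{1/2}$ is convex in $x$, hence psh.

Up to a bounded term, $\ell$ is the support function of the anticanonical polytope of $X$, which contains the origin in its interior. So $\ell$ and $\rho$ are both comparable to $1+|x|$. Thus $U$ is a Calabi--Yau potential of exponent $2$, and Theorem \ref{main} applies.
\end{proof}

When $n=1$, the classification of \cite{DHS} identifies this flow with the King--Rosenau solution.

\begin{thebibliography}{DGL26b}

\bibitem[BKN12]{BKN} I.~Bakas, S.~Kong, L.~Ni, \emph{Ancient solutions of Ricci flow on spheres and generalized Hopf fibrations}, J. reine angew. Math. 663 (2012).

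\bibitem[BM87]{BM} S.~Bando, T.~Mabuchi, \emph{Uniqueness of Einstein K\"ahler metrics modulo connected group actions}, Adv. Stud. Pure Math. 10 (1987).

\bibitem[BL18]{BL} R.~Berman, C.~H.~Lu, \emph{From the K\"ahler--Ricci flow to moving free boundaries and shocks}, J. \'Ec. polytech. Math. 5 (2018).

\bibitem[Ber15]{Ber} B.~Berndtsson, \emph{The openness conjecture and complex Brunn--Minkowski inequalities}, Abel Symp. 10, Springer (2015).

\bibitem[BG22]{BG} O.~Biquard, H.~Guenancia, \emph{Degenerating K\"ahler--Einstein cones, locally symmetric cusps, and the Tian--Yau metric}, Invent. Math. 230 (2022).

\bibitem[BK07]{BK} Z.~B\l ocki, S.~Ko\l odziej, \emph{On regularization of plurisubharmonic functions on manifolds}, Proc. Amer. Math. Soc. 135 (2007).

\bibitem[BLT22]{BLT} T.~Bourni, M.~Langford, G.~Tinaglia, \emph{Ancient mean curvature flows out of polytopes}, Geom. Topol. 26 (2022).

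\bibitem[BrK17]{BrK} S.~Brendle, N.~Kapouleas, \emph{Gluing Eguchi--Hanson metrics and a question of Page}, Comm. Pure Appl. Math. 70 (2017).

\bibitem[ByL21]{ByL} D.~Bykov, D.~L\"ust, \emph{Deformed $\sigma$-models, Ricci flow and Toda field theories}, Lett. Math. Phys. 111 (2021).

\bibitem[Cao85]{Cao} H.-D.~Cao, \emph{Deformation of K\"ahler metrics to K\"ahler--Einstein metrics on compact K\"ahler manifolds}, Invent. Math. 81 (1985).

\bibitem[DHS12]{DHS} P.~Daskalopoulos, R.~Hamilton, N.~\v{S}e\v{s}um, \emph{Classification of ancient compact solutions to the Ricci flow on surfaces}, J. Differential Geom. 91 (2012).

\bibitem[DK01]{DK} J.-P.~Demailly, J.~Koll\'ar, \emph{Semi-continuity of complex singularity exponents and K\"ahler--Einstein metrics on Fano orbifolds}, Ann. Sci. \'Ec. Norm. Sup\'er. 34 (2001).

\bibitem[DGL26a]{DGL1} E.~Di~Nezza, V.~Guedj, C.~H.~Lu, \emph{K\"ahler--Ricci flow: from divisors to cusps}, arXiv:2606.15816.

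\bibitem[DGL26b]{DGL2} E.~Di~Nezza, V.~Guedj, C.~H.~Lu, \emph{Geometric smoothing by the K\"ahler--Ricci flow}, arXiv:2607.08325.

\bibitem[DL17]{DL} E.~Di~Nezza, C.~H.~Lu, \emph{Uniqueness and short time regularity of the weak K\"ahler--Ricci flow}, Adv. Math. 305 (2017).

\bibitem[GZ17]{GZ} V.~Guedj, A.~Zeriahi, \emph{Regularizing properties of the twisted K\"ahler--Ricci flow}, J. reine angew. Math. 729 (2017).

\bibitem[Hei12]{Hein} H.-J.~Hein, \emph{Gravitational instantons from rational elliptic surfaces}, J. Amer. Math. Soc. 25 (2012).

\bibitem[HSVZ22]{HSVZ} H.-J.~Hein, S.~Sun, J.~Viaclovsky, R.~Zhang, \emph{Nilpotent structures and collapsing Ricci-flat metrics on the K3 surface}, J. Amer. Math. Soc. 35 (2022).

\bibitem[Kin93]{King} J.~R.~King, \emph{Exact polynomial solutions to some nonlinear diffusion equations}, Phys. D 64 (1993).

\bibitem[Ko\l98]{Kol} S.~Ko\l odziej, \emph{The complex Monge--Amp\`ere equation}, Acta Math. 180 (1998).

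\bibitem[Li24]{Li} Y.~Li, \emph{Ancient solutions to the K\"ahler Ricci flow}, Geom. Topol. 28 (2024).

\bibitem[Ros95]{Ros} P.~Rosenau, \emph{Fast and superfast diffusion processes}, Phys. Rev. Lett. 74 (1995).

\bibitem[SW12]{SW} M.~Sherman, B.~Weinkove, \emph{Interior derivative estimates for the K\"ahler--Ricci flow}, Pacific J. Math. 257 (2012).

\bibitem[Sho79]{Sho} V.~V.~Shokurov, \emph{Smoothness of the general anticanonical divisor on a Fano 3-fold}, Izv. Akad. Nauk SSSR Ser. Mat. 43 (1979).

\bibitem[ST17]{ST} J.~Song, G.~Tian, \emph{The K\"ahler--Ricci flow through singularities}, Invent. Math. 207 (2017).

\bibitem[SoW13]{SoW} J.~Song, B.~Weinkove, \emph{An introduction to the K\"ahler--Ricci flow}, Lecture Notes in Math. 2086, Springer (2013).

\bibitem[TY90]{TY} G.~Tian, S.-T.~Yau, \emph{Complete K\"ahler manifolds with zero Ricci curvature I}, J. Amer. Math. Soc. 3 (1990).

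\bibitem[TZ13]{TZ} G.~Tian, X.~Zhu, \emph{Convergence of the K\"ahler--Ricci flow on Fano manifolds}, J. reine angew. Math. 678 (2013).

\bibitem[T\^o17]{To} T.~D.~T\^o, \emph{Regularizing properties of complex Monge--Amp\`ere flows}, J. Funct. Anal. 272 (2017).

\end{thebibliography}

\end{document}
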